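\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[Thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\DeclareMathOperator{\sgn}{sgn}

\title{Unfolding of Type II blow-up for supercritical harmonic map heat flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $d\ge7$ the harmonic map heat flow from $\R^d$ to $S^d$ has equivariant solutions that blow up at the Type II rates $(T-t)^{l/\gamma}$, first constructed by Biernat and Seki. We follow the flow through its singularities and show that any finite list of blow-up times and of such rates is realized by a single solution with smooth initial data. We then describe all equivariant solutions close to an arbitrary singular one. Near a singularity with the $l$-th rate, their singular times are the real roots of a polynomial of degree $l$. This polynomial depends continuously on the data and governs the gradient at the origin, and every monic polynomial close to $(t-T)^l$ occurs. It follows that the $l$-th rate has codimension exactly $l-1$ and that the first rate is generic, as numerical experiments had suggested.
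\end{abstract}

\section{Introduction}

The Dirichlet energy of a map $F$ between Riemannian manifolds is $\frac12\int|\nabla F|^2$. Its negative gradient flow, the harmonic map heat flow, was introduced by Eells and Sampson \cite{ES} in order to deform a given map into a harmonic one. If the target is positively curved, $|\nabla F|$ may become unbounded in finite time. One then wants to know which singularities occur, what the flow does after them, and which of them survive a perturbation of the initial map.

We study these questions for $1$-equivariant maps $F=(\cos u,\ \sin u\; x/|x|)$ from $\R^d$ to $S^d$, where $u=u(r,t)$ and $r=|x|$. For such maps the flow reduces to
\begin{equation}\label{eq:u}
\partial_tu=\Delta_du-\frac{d-1}{2r^2}\sin(2u),\qquad \Delta_n:=\partial_r^2+\frac{n-1}{r}\partial_r .
\end{equation}
We take initial data in the Banach space $X$ of continuous functions on $[0,\infty)$ with finite norm $\sup_{r>0}|u_0(r)|/\min(r,1)$. Singularities form only at the origin, and their length scale is
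\[
R(t):=1/|\partial_ru(0,t)| .
\]
A blow-up at time $T$ is of Type I if $R(t)\ge c\sqrt{T-t}$ for some $c>0$, and of Type II otherwise.

The mechanism depends on the dimension. For $d=2$ a harmonic map bubbles off, and a discrete family of rates was predicted in \cite{BHK} and constructed in \cite{RS}. For $3\le d\le6$ there are self-similar solutions \cite{Fan}, including a stable one (see \cite{AKS} and the references there), and the flow out of a singularity need not be unique \cite{BB,GGM}. From now on $d\ge7$. In this range there are no self-similar shrinking solutions \cite{BW}. Put
\[
\omega=\sqrt{d^2-8d+8},\qquad \gamma=\tfrac12(d-2-\omega)\in(1,2],
\]
so that $\gamma=2$ only for $d=7$. Biernat \cite{B} derived formally the rates $R(t)\sim(T-t)^{l/\gamma}$, $l=1,2,\dots$, with a logarithmic correction in the \emph{neutral case} $(d,l)=(7,1)$. He also found numerical evidence that $l=1$ is generic. Biernat and Seki \cite{BS} proved that each non-neutral rate is attained by some solution. Ghoul, Ibrahim and Nguyen \cite{GIN} gave another construction and showed that their solutions persist under perturbation once $l-1$ parameters are adjusted. The neutral case was treated in \cite{G,BS2}. These results concern particular solutions, and they stop at the first blow-up time.

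Germain, Ghoul and Miura \cite{GGM} proved that bounded solutions of \eqref{eq:u} are unique for $d\ge7$. In fact every $u_0\in X$ generates exactly one bounded solution for all $t\ge0$, and it is smooth for $r,t>0$ (Proposition~\ref{prop:exist}). We call a time $T>0$ \emph{regular} if $F$ is smooth in a space-time neighborhood of $(0,T)$, and \emph{singular} otherwise. We shall see that $u(0,t):=\lim_{r\to0}u(r,t)$ exists at all times.

Let $U$ be the stationary solution with $U(0)=0$ and $U'(0)=1$, extended as an odd function. It satisfies $U'>0$, and $Q:=\pi/2-U$ satisfies $r^\gamma Q(r)\to h$ as $r\to\infty$, for a constant $h>0$; see \cite[Appendix]{B} or \cite[Lemma 2.1]{GIN}. Set
\[
\kappa=\frac{9}{8\sqrt\pi\,h}\int_0^\infty(2Q-\sin2Q)\,r^2\,dr\quad\text{if }d=7,\qquad \kappa=0\quad\text{if }d\ge8 .
\]
We say that a singular time $T$ has \emph{order} $l\ge1$ if, as $t\to T$ \emph{from both sides},
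\begin{equation}\label{eq:order}
R(t)=\begin{cases}(\alpha+o(1))\,|t-T|^{l/\gamma}\ \text{ for some }\alpha>0,&(d,l)\ne(7,1),\\[2pt]
(\kappa^{-1}+o(1))\,|t-T|^{1/2}\big/\big|\log|t-T|\big|,&(d,l)=(7,1).\end{cases}
\end{equation}
Our first result extends the main theorem of \cite{BS} from one singularity to an arbitrary finite sequence.

\begin{Thm}\label{th:exist}
Let $d\ge7$, let $0<T_1<\dots<T_n$, and let $l_1,\dots,l_n\ge1$ be integers. There is a smooth $u_0$ with values in $[0,\pi]$, zero near the origin and equal to $0$ or to $\pi$ for large $r$, whose singular times are exactly $T_1,\dots,T_n$, and for which $T_i$ has order $l_i$.
\end{Thm}

The second result is a normal form, analogous to the Weierstrass preparation theorem, for all solutions near a singular one. Let $\mathbb P_l$ denote the affine space of real monic polynomials of degree $l$.

\begin{Thm}\label{th:normal}
Let $d\ge7$ and let $T$ be any singular time of a solution $\bar u$ with data $\bar u_0\in X$. Then $T$ has an order $l$, and there are $\alpha>0$ and $\sigma\in\{\pm1\}$ with the following property. For each $\varepsilon>0$ there are an interval $I$ centered at $T$, a neighborhood $\mathcal U\subset X$ of $\bar u_0$, and a continuous map $\mathcal U\ni u_0\mapsto p\in\mathbb P_l$ sending $\bar u_0$ to $(t-T)^l$, such that:
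\begin{enumerate}
\item[(i)] The singular times of $u$ in $I$ are exactly the real roots of $p$, and their orders are the multiplicities of these roots.
\item[(ii)] On $I$ we have $u(0,t)=\bar u(0,T)-\frac\pi2\sigma\sgn p(t)$, and at the regular times in $I$
\[
1-\varepsilon\le R(t)\left(\frac{1}{\alpha|p(t)|^{1/\gamma}}+\kappa\,\frac{|\log\delta(t)|}{\sqrt{\delta(t)}}\right)\le1+\varepsilon .
\]
Here $\delta(t)$ is the distance from $t$ to the real roots of $p$. The second term is absent if there are none, or if $d\ge8$.
\item[(iii)] Every polynomial in $\mathbb P_l$ close to $(t-T)^l$ occurs. More generally, let $T_1<\dots<T_n$ be singular times of $\bar u$, with orders $l_i$ and associated maps $p_i$. Then $(p_1,\dots,p_n)$ maps each small neighborhood of $\bar u_0$ in $\bar u_0+C_c^\infty(0,\infty)$ onto a neighborhood of $((t-T_1)^{l_1},\dots,(t-T_n)^{l_n})$.
\end{enumerate}
\end{Thm}

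The third result establishes the stability hierarchy predicted in \cite{B,BS}.

\begin{Thm}\label{th:generic}
Let $d\ge7$.
\begin{enumerate}
\item[(i)] Fix $T_*>0$ and $l_1,\dots,l_n\ge1$. Let $\Sigma$ be the set of all $u_0\in X$ for which $T_*$ is regular and there are exactly $n$ singular times in $(0,T_*)$, of successive orders $l_1,\dots,l_n$. Then $\Sigma$ is a nonempty $C^1$ submanifold of $X$ of codimension $\sum_i(l_i-1)$, and these singular times are $C^1$ functions on $\Sigma$.
\item[(ii)] The data whose first singular time has order one form an open subset of $X$, which is dense in the set of all data that blow up. The data all of whose singular times have order one form a dense $G_\delta$ subset of $X$.
\item[(iii)] Data with a limit in $\pi\mathbb Z$ as $r\to\infty$ have finitely many singular times. Among such data, those with only singular times of order one form an open and dense set.
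\end{enumerate}
\end{Thm}

\begin{remark}
The solution leaves each singularity at the rate at which it entered. The image of the origin jumps to the opposite pole if $l$ is odd and returns to the same pole if $l$ is even. Arbitrarily small perturbations split a singularity of order $l$ into singularities of orders $m_1,\dots,m_j$ if and only if $l-\sum m_i$ is even and nonnegative. In particular, a singularity can be perturbed away exactly when its order is even. For $d\ge8$ the estimate in Theorem~\ref{th:normal}(ii) can be made an identity with a continuous factor (Remark~\ref{rem:exact}). All statements concern equivariant maps only.
\end{remark}

\begin{remark}
For radial solutions of the supercritical equation $u_t=\Delta u+u^p$, Type II solutions were found by Herrero and Vel\'azquez \cite{HV2}, and their rates were classified by Matano \cite{Ma} and Mizoguchi \cite{Mi2}. The existence of an order, as far as $t<T$ is concerned, is the counterpart of that classification, and here it serves as a preliminary step. For the same equation, solutions that blow up several times were constructed in \cite{Mi1,MV}, and generic blow-up was studied in \cite{HV1,MM}.
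\end{remark}

\begin{remark}
We use the Hilbert space and the spectral decomposition of \cite{B,BS}. The starting point is that the flow in similarity variables is of class $C^{1,\theta}$ on this space, so that invariant manifold theory \cite{HPS} applies at the equatorial map. The other borrowed tools are Poon's frequency function \cite{P}, the backward uniqueness theorem of Escauriaza, Seregin and \v Sver\'ak \cite{ESS}, and Michael's selection theorem \cite{M}.
\end{remark}

\section{Formal derivation of the normal form}

This section fixes notation and explains why polynomials appear. Put
\[
v=\frac\pi2-u,\qquad w=r^\gamma v,\qquad N=d-2\gamma=\omega+2\ge3,\qquad g(v)=(d-1)\Big(v-\frac12\sin2v\Big).
\]
We use $u$, $v$ and $w$ interchangeably for the same solution. Since $\gamma^2-(d-2)\gamma+d-1=0$, equation \eqref{eq:u} becomes
\begin{equation}\label{eq:w}
\partial_tw=\Delta_Nw-r^{\gamma-2}g(r^{-\gamma}w),\qquad g'(v)=2(d-1)\sin^2v\ge0 .
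\end{equation}
It is invariant under $v\mapsto-v$, under $v\mapsto v+\pi$, and under parabolic scaling of $v$. Note that $|g(v)|\le C\min(|v|,|v|^3)$.

Where $v$ is small, $w$ nearly solves the radial heat equation in dimension $N$. The solution of that equation with a given analytic trace $q(t)$ at $r=0$ is
\[
P_q(r,t)=\sum_{j\ge0}\frac{q^{(j)}(t)\,r^{2j}}{4^j\,j!\,(N/2)_j},
\]
where $(a)_j$ is the rising factorial. Near the origin we expect a boundary layer $v\approx\pm Q(r/R(t))$, for which $w\approx\pm hR^\gamma$ when $r\gg R$. Matching this with $w\approx P_q$ gives
\[
\pm hR(t)^\gamma\approx q(t).
\]
The choice $q=(T-t)^l$ yields the rates of \cite{B,BS}. In general, singular times should behave like the zeros of an analytic function, and a perturbation should replace a zero of order $l$ by a polynomial of degree $l$.

The difficulty is that $R^\gamma$ is not known to be a smooth function of $t$, while the roots may cluster at many unrelated scales. We therefore repeat the matching at every scale. Near a zero of order $l$ the size of $v$ at $r^2\approx|t-T|$ is $|t-T|^{l-\gamma/2}$, so the errors are summable unless $(d,l)=(7,1)$. In that case they add up to the logarithm.

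\section{Preliminaries}

A \emph{solution} is a bounded classical solution of \eqref{eq:u} in $r>0$, continuous there up to the initial time. No condition is imposed at $r=0$. We write $e^{t\Delta_N}$ for the radial heat semigroup, which has a positive kernel.

\begin{Prop}\label{prop:exist}
Let $u$ be a subsolution and $u'$ a supersolution of \eqref{eq:u} on $(r_1,r_2)\times(t_1,t_2]$, where $0\le r_1<r_2\le\infty$. If $u-u'$ is bounded above and $u\le u'$ on the part of the parabolic boundary where $0<r<\infty$, then $u\le u'$. Every bounded continuous function on $(0,\infty)$ is the initial value of a unique global solution, and
\begin{equation}\label{eq:interior}
|\partial_r^i\partial_t^ju|\le C_{ij}\min(r,\sqrt t)^{-i-2j},
\end{equation}
with constants depending on $\sup|u_0|$. Any two solutions satisfy
\begin{equation}\label{eq:dom}
|w-w'|(\cdot,t)\le e^{(t-t_1)\Delta_N}|w-w'|(\cdot,t_1),\qquad t\ge t_1 .
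\end{equation}
\end{Prop}

\begin{proof}
The function $Z=r^\gamma(u-u')$ satisfies $Z\le Cr^\gamma$, and $\partial_tZ\le\Delta_NZ$ where $Z>0$. The caloric function $P=P_{1+(t-t_1)^2}$ is at least $1+cr^4$. Hence $Z-\epsilon P$ is negative near $r=0$ and near $r=\infty$, and the maximum principle gives $Z\le\epsilon P$ for every $\epsilon>0$. Subtracting also $e^{(t-t_1)\Delta_N}|Z(\cdot,t_1)|$ gives \eqref{eq:dom}. For existence, solve the Dirichlet problem on $(1/n,n)$ with boundary values taken from $u_0$, and let $n\to\infty$. The constant solutions in $\frac\pi2\mathbb Z$ give uniform bounds. Scaled interior estimates give compactness and \eqref{eq:interior}.
\end{proof}

If $|u|\le Cr$ near $(0,T)$, then $u/r$ is a bounded solution of a smooth semilinear heat equation on $\R^{d+2}\setminus\{0\}$, as observed in \cite{BS}. The singularity is removable, so $T$ is regular, with local derivative bounds depending only on $C$ and the neighborhood. For $u_0\in X$ we may compare with $\pm rb(t)$, where $b'=\frac23(d-1)b^3$. Thus all small times are regular, uniformly for bounded sets of data.

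In the variable $x=\log r$, stationary solutions satisfy $u''+(d-2)u'=\frac{d-1}2\sin2u$, and the quantity $u'^2-(d-1)\sin^2u$ strictly decreases along nonconstant orbits. A bounded stationary solution therefore tends to an equilibrium as $x\to-\infty$. The equilibria in $\frac\pi2+\pi\mathbb Z$ minimize this quantity, and those in $\pi\mathbb Z$ are saddles. So the bounded stationary solutions are
\begin{equation}\label{eq:stat}
u=\tfrac\pi2+j\pi\qquad\text{and}\qquad u=j\pi+U(ar),\qquad j\in\mathbb Z,\ a\in\R .
\end{equation}

\begin{Lem}\label{lem:barrier}
For $a\in\R$ and $\epsilon>0$ there is $\eta>0$ with the following property. If a solution satisfies $u\le U(ar)+\eta r^{-\gamma}$ on $(0,1]\times[-1,0]$, then $u(r,0)\le U((a+\epsilon)r)$ on $(0,1]$. The analogous statement holds for lower bounds.
\end{Lem}

\begin{proof}
Let $m=1+d/4$ and $u'=U((a+\epsilon+\epsilon t/2)r)+\eta|t|^mr^{1-d/2}$. We have
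$(\Delta_d+(d-1)r^{-2})r^{1-d/2}=-\frac{\omega^2}4r^{-1-d/2}$. Since $U'>0$ and the sine is $1$-Lipschitz, on $(0,1]\times[-1,0]$ we get
\[
\partial_tu'-\Delta_du'+\frac{d-1}{2r^2}\sin2u'\ge cr+\eta|t|^{m-1}r^{-1-d/2}\Big(\frac{\omega^2}4|t|-mr^2\Big),
\]
with $c=c(a,\epsilon)>0$. The last term is negative only if $|t|\le Cr^2$, and there it is at least $-C\eta r$. So $u'$ is a supersolution for small $\eta$. Since $d/2-1>\gamma$, we have $u\le u'$ at $t=-1$. For small $\eta$ the same holds at $r=1$. Proposition~\ref{prop:exist} gives the upper bound, and $u\mapsto-u$ gives the lower one.
\end{proof}

We now pass to similarity variables. Let $\nu$ be the probability measure on $(0,\infty)$ proportional to $y^{N-1}e^{-y^2/4}dy$, and let $\HH=L^2(\nu)$, with norm $\|\cdot\|$. Let
\[
L=-\Delta_N+\tfrac y2\partial_y,\qquad A=L-\tfrac\gamma2,
\]
with form domain $\{f\in\HH:f'\in\HH\}$. Since $N>2$, the space $C_c^\infty(0,\infty)$ is dense in this domain, and Hardy's inequality $\|f/y\|\le C(\|f'\|+\|f\|)$ holds. Up to conjugation by $y^\gamma$, $A$ is the operator of \cite{BS}. The Laguerre polynomials give an orthonormal basis $(\phi_n)_{n\ge0}$ with $L\phi_n=n\phi_n$, which we normalize by
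\[
\beta_n\phi_n(y)=P_{t^n}(y,-1)=(-1)^n\frac{L_n^{(\omega/2)}(y^2/4)}{L_n^{(\omega/2)}(0)},\qquad \beta_n=\Big(\frac{n!}{(N/2)_n}\Big)^{1/2}.
\]
For a function $Z(r,t)$, and for a solution, we write
\[
Z_{T,\tau}(y)=Z(\sqrt\tau\,y,T-\tau),\qquad \psi_{T,\tau}=\tau^{-\gamma/2}w_{T,\tau}=y^\gamma v_{T,\tau}.
\]
As a function of $s=-\log\tau$, the element $\psi=\psi_{T,\tau}$ of $\HH$ solves
\begin{equation}\label{eq:psi}
\partial_s\psi=-A\psi-y^{\gamma-2}g(y^{-\gamma}\psi).
\end{equation}
Taylor expansion of $q$ at $T$ gives
\begin{equation}\label{eq:taylor}
(P_q)_{T,\tau}=\sum_{n\ge0}\beta_n\tau^n\frac{q^{(n)}(T)}{n!}\,\phi_n .
\end{equation}
The norm of $\HH$ controls solutions on both sides of $T$, as the next lemma shows.

\begin{Lem}\label{lem:point}
Suppose that $|Z(\cdot,t)|\le e^{(t-T+\tau)\Delta_N}|Z(\cdot,T-\tau)|$ for $|t-T|<\tau$. This holds, for instance, for $Z=w-w'$ and for $Z=w$. Then, for $|t-T|<\tau$,
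\[
|Z(r,t)|\le\Big(1-\frac{(t-T)^2}{\tau^2}\Big)^{-N/4}\exp\Big(\frac{r^2}{4(T+\tau-t)}\Big)\,\|Z_{T,\tau}\| .
\]
\end{Lem}

\begin{proof}
By scaling let $T=0$ and $\tau=1$. For $f\in\HH$ and $|t|<1$ we have $e^{(t+1)\Delta_N}f=\sum\langle f,\phi_n\rangle P_{t^n}/\beta_n$. The Hille--Hardy formula \cite[(18.18.27)]{DLMF} reads
\[
\sum_{n\ge0}\frac{P_{t^n}(r,t)^2}{\beta_n^2}=(1-t^2)^{-N/2}e^{tz}\sum_{j\ge0}\frac{(z^2/4)^j}{j!\,(N/2)_j},\qquad z=\frac{r^2}{2(1-t^2)} .
\]
The last sum is at most $\cosh z\le e^z$. Apply the Cauchy--Schwarz inequality with $f=|Z(\cdot,-1)|$.
\end{proof}

Let $S_s$ be the time-$s$ map of \eqref{eq:psi}, and let $S=S_1$. It is defined at first on the dense subspace $\mathcal D\subset\HH$ of functions $y^\gamma v$ with $v$ bounded and continuous.

\begin{Lem}\label{lem:C1}
For $s>0$ the map $S_s$ extends to a $C^1$ map of $\HH$ whose derivative is bounded and H\"older continuous with some exponent $\theta>0$, locally uniformly in $s$. Moreover $S_s(0)=0$ and $DS_s(0)=e^{-sA}$. For fixed $\tau$, the map $(u_0,T)\mapsto\psi_{T,\tau}$ is $C^1$ from $X\times(\tau,\infty)$ to $\HH$.
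\end{Lem}

\begin{proof}
For measurable $V$ with $0\le V\le2(d-1)$, consider
\begin{equation}\label{eq:lin}
\partial_sZ+LZ+Vy^{-2}Z=0,\qquad Z(0)=f\in\HH .
\end{equation}
By Hardy's inequality this problem has a unique variational solution \cite{LM}. The energy identity gives $\|Z(s)\|\le\|f\|$ and $\int_0^s\|Z/y\|^2\le C\|f\|^2$. Testing with $(\pm Z-e^{-sL}|f|)_+$ gives $|Z|\le e^{-sL}|f|$. By Lemma~\ref{lem:point}, at times in $[s/2,s]$ we therefore have $|Z|\le C\|f\|e^{ay^2}$, where $a=1/(4+4e^{s/2})<1/8$. The adjoint problem has the same form, with time reversed.

Write $M_Vf=Z(s)$. If $Z^*$ solves the adjoint problem with potential $V'$ and final value $f^*$, then
\[
\langle(M_V-M_{V'})f,f^*\rangle=\int_0^s\!\!\int(V'-V)\,y^{-2}ZZ^*\,d\nu\,ds' .
\]
On $[s/2,s]$ use the pointwise bound for $Z$ and the integral bound for $Z^*/y$. On $[0,s/2]$ exchange their roles. This yields
\[
\|M_V-M_{V'}\|\le C\sup_{s'}\big\|(V-V')\,y^{-1}e^{ay^2}\big\| .
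\]
Suppose that $|V-V'|\le C\min(1,y^{-\gamma}\chi)$ with $\chi\ge0$. Then $|V-V'|\le Cy^{-\gamma\theta}\chi^\theta$, and H\"older's inequality gives
\begin{equation}\label{eq:holder}
\|M_V-M_{V'}\|\le C\sup_{s'}\|\chi\|^\theta .
\end{equation}
Indeed, $(y^{-2-2\gamma\theta}e^{2ay^2})^{1/(1-\theta)}$ is $\nu$-integrable for small $\theta$, because $N>2$ and $a<1/8$.

Let $\psi,\psi'\in\mathcal D$ generate the solutions $v,v'$. By \eqref{eq:interior}, $e^{-\gamma s/2}(S_s\psi-S_s\psi')$ is the variational solution of \eqref{eq:lin} with $V=\int_0^1g'(v'+\vartheta(v-v'))\,d\vartheta$. Hence $S_s\psi-S_s\psi'=M(\psi,\psi')(\psi-\psi')$, where $M(\psi,\psi')=e^{\gamma s/2}M_V$. In particular $S_s$ is Lipschitz. Since $g'$ is bounded and Lipschitz, \eqref{eq:holder} shows that $M(\psi,\psi')$ is H\"older continuous in $(\psi,\psi')$ in operator norm. So $S_s$ and $M$ extend to $\HH$, with $DS_s(\psi)=M(\psi,\psi)$ and $M(0,0)=e^{-sA}$.

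Finally, $\psi_{T,\tau}=S_{\log(T/\tau)}\psi_{T,T}$, and $\psi_{T,T}$ is a continuous affine function of $u_0$. So the derivative in $u_0$ exists and is H\"older continuous in $u_0$, locally uniformly in $T$. It is also norm continuous in $T$. Indeed, solutions of the linearization of \eqref{eq:w} coming from the unit ball of $X$ are bounded by $C(1+r)^\gamma$ on bounded time intervals, and are locally equicontinuous in $r,t>0$. The derivative in $T$ is $y^\gamma(\partial_tv)_{T,\tau}$, which is continuous by \eqref{eq:interior} and dominated convergence.
\end{proof}

\begin{Cor}\label{cor:reg}
For $j\in\mathbb Z$ and $a\in\R$ there is $\eta>0$ such that $T$ is regular, with $u(0,T)=j\pi$, whenever $\|\psi_{T,\tau}-y^\gamma(\frac\pi2-j\pi-U(ay))\|\le\eta$ for some $\tau$. The set of pairs $(u_0,t)\in X\times(0,\infty)$ with $t$ regular is open. On this set $u(0,t)$ is locally constant and $\partial_ru(0,t)$ is continuous.
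\end{Cor}

\begin{proof}
Scale so that $\tau=4$. Lemma~\ref{lem:point} gives $|u-j\pi-U(ar/2)|\le C\eta r^{-\gamma}$ for $r\le1$ and $|t-T|\le2$. Lemma~\ref{lem:barrier} then gives $|u-j\pi|\le Cr$ for $r\le1$ and $|t-T|\le1$. At a regular time the hypothesis holds with $a=0$ and a fixed small $\tau$, for all nearby data. Hence the nearby solutions have uniform derivative bounds near $(0,T)$, and the remaining claims follow.
\end{proof}

Let $v_k$ be solutions, let $0<\epsilon_k\to0$, and let $q$ be analytic on an open interval $I$. We write \emph{$w_k/\epsilon_k\rightsquigarrow q$ on $I$} if $w_k/\epsilon_k\to P_q$ smoothly on compact subsets of $(0,\infty)\times I$, and if
\[
(w_k)_{T_k,\tau}/\epsilon_k\to(P_q)_{T,\tau}\ \text{ in }\HH\qquad\text{whenever }T_k\to T\text{ and }[T-\tau,T+\tau]\subset I .
\]

\begin{Lem}\label{lem:limit}
If $(w_k)_{T,\tau}/\epsilon_k$ converges weakly to $f$ in $\HH$, then $w_k/\epsilon_k\rightsquigarrow q$ on $(T-\tau,T+\tau)$, where $q$ is determined by $(P_q)_{T,\tau}=f$ and \eqref{eq:taylor}.
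\end{Lem}

\begin{proof}
Let $T=0$ and $\tau=1$. The series $q=\sum\langle f,\phi_n\rangle t^n/\beta_n$ converges for $|t|<1$, and $P_q=e^{(t+1)\Delta_N}f$. By Lemma~\ref{lem:point} and $|g(v)|\le C|v|^3$, every subsequence of $w_k/\epsilon_k$ has a further subsequence that converges smoothly in $r>0$ to a solution $Z$ of $\partial_tZ=\Delta_NZ$. This limit obeys the bound of Lemma~\ref{lem:point}, up to a constant factor. Lemma~\ref{lem:C1} gives $Z=P_q$ for $t<0$. For $-\frac12\le t\le t_1<t_2<1$ and every $\epsilon>0$, the maximum principle gives
\[
|Z-P_q|\le\epsilon\big(r^{2-N}+(t_2-t)^{-N/2}e^{r^2/(4(t_2-t))}\big).
\]
So $Z=P_q$ on $(-1,1)$. The convergence in $\HH$ follows by dominated convergence, since Lemma~\ref{lem:point} provides a majorant $Ce^{ay^2}$ with $a<1/8$.
\end{proof}

We shall use backward uniqueness in the following form \cite{ESS}.
\begin{quote}
(BU) If $z$ is bounded and satisfies $|\partial_tz-\Delta z|\le C|z|$ on $\{x\in\R^d:|x|>r_0\}\times[t_1,t_2]$, and if $z(\cdot,t_2)=0$ there, then $z\equiv0$ there.
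\end{quote}

\section{Proof of the main results}\label{sec:main}

We first state six lemmas and deduce the theorems from them. The first is proved at the end of this section and the others in Sections~\ref{sec:sing}--\ref{sec:lin}. Their proofs do not use the theorems. The first lemma justifies the matching away from the zeros of $q$.

\begin{Lem}\label{lem:inner}
Let $w_k/\epsilon_k\rightsquigarrow q$ on $I$, and let $t_k\to t_0\in I$ with $q(t_0)\ne0$. Put $\sigma=\sgn q(t_0)$ and define $\lambda_k$ by $h\lambda_k^\gamma=\epsilon_k|q(t_0)|$. For large $k$ the time $t_k$ is regular, $v_k(0,t_k)=\sigma\pi/2$, and $\sigma v_k(\cdot,t_k)>0$ on an interval $(0,r_0]$ independent of $k$. Moreover $R_k(t_k)/\lambda_k\to1$, and $v_k(\lambda_k\xi,t_k)\to\sigma Q(\xi)$ for every $\xi>0$.
\end{Lem}

\begin{Lem}\label{lem:type}
Let $u_0\in X$ and $T>0$. The limit $v(0,T)$ exists, and it lies in $\pi\mathbb Z$ exactly when $T$ is singular. In that case, after subtracting $v(0,T)$ from $v$, there are $l\ge1$ and $\sigma\in\{\pm1\}$ such that $\psi_{T,\tau}\to0$ and $\psi_{T,\tau}/\|\psi_{T,\tau}\|\to\sigma\phi_l$ as $\tau\to0$.
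\end{Lem}

We call $(l,\sigma)$ the \emph{mode} of $T$. From now on $v$ may be shifted by any element of $\pi\mathbb Z$. The mode can be read off from nonlinear versions of the spectral coefficients.

\begin{Lem}\label{lem:coef}
For each integer $\ell\ge1$ there are a ball $B\subset\HH$ about $0$ and $C^1$ functions $c_0,\dots,c_\ell$ on $B$, with linearly independent differentials, such that $c_j(0)=0$ and $Dc_j(0)=\langle\cdot,\phi_j\rangle$. If $u_0\in X$ and $\psi=\psi_{T,\tau}\in B$, then:
\begin{enumerate}
\item[(a)] $v(0,T)=\frac\pi2\sgn c_0(\psi)$;
\item[(b)] for $1\le l\le\ell$, the time $T$ is singular with mode $(l,\sigma)$ if and only if $c_0(\psi)=\dots=c_{l-1}(\psi)=0$ and $\sigma c_l(\psi)>0$.
\end{enumerate}
\end{Lem}

For a real polynomial $p\ne0$, let $\delta_p(t)\in[0,\infty]$ be the distance from $t$ to its \emph{complex} roots. Put
\[
\Gamma[p](t)=\Big(\frac{h}{|p(t)|}\Big)^{1/\gamma}+\kappa\Lambda(\delta_p(t)),\qquad \Lambda(\delta)=\delta^{-1/2}\log_+(1/\delta).
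\]
We say that solutions $v_k$ \emph{follow} polynomials $p_k$ \emph{at} $t_0$ if, for every sequence $t_k\to t_0$,
\[
v_k(0,t_k)=\tfrac\pi2\sgn p_k(t_k)\ \text{ for large }k,\qquad R_k(t_k)\,\Gamma[p_k](t_k)\to1 .
\]
The limit is taken over the indices with $p_k(t_k)\ne0$. Equivalently, for each $\varepsilon>0$ the identity and the bound $|R_k\Gamma[p_k]-1|<\varepsilon$ hold for all large $k$ on a neighborhood of $t_0$ independent of $k$.

\begin{Lem}\label{lem:small}
Let $w_k/\epsilon_k\rightsquigarrow q$ near $t_0$, where $q(t)=c(t-t_0)^m+O(|t-t_0|^{m+1})$ and $c\ne0$. Then, along a subsequence, there are $p_k\in\mathbb P_m$ with $p_k\to(t-t_0)^m$ such that $v_k$ follows $c\epsilon_kp_k$ at $t_0$.
\end{Lem}

\begin{Lem}\label{lem:near}
Let $u_0\in X$, let $v(0,T)=0$, and let $T$ have mode $(l,\sigma)$. There is $b>0$ such that the constant sequence $v$ follows $\sigma b(t-T)^l$ at $T$. If $u_{0,k}\to u_0$ in $X$, then along a subsequence there are $p_k\in\mathbb P_l$ with $p_k\to(t-T)^l$ such that $v_k$ follows $\sigma bp_k$ at $T$. In the neutral case both statements hold for every $b>0$.
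\end{Lem}

Thus a singular time with mode $(l,\sigma)$ is isolated and has order $l$ in the sense of \eqref{eq:order}, and $v(0,t)=\sigma\pi/2$ just after it. Since singular times form a closed set that stays away from $0$, every bounded interval contains finitely many. Different orders give different growth of $1/R$. Hence:
\begin{equation}\label{eq:mult}
\parbox{0.82\textwidth}{if $R\,\Gamma[p]$ is bounded above and below by positive constants near a singular time, then the order of that time is its multiplicity as a root of $p$.}
\end{equation}

Now let $T_1<\dots<T_n$ be singular times, of orders $l_i$, of a solution $\bar u$ with $\bar u_0\in X$. Fix $\ell\ge\max l_i$ and a small $\tau>0$. Define
\[
c^i_j(u_0,t)=c_j(\psi_{t,\tau}),\qquad\text{where $\psi$ is formed from }v^i=\bar u(0,T_i)-u .
\]
By Lemmas~\ref{lem:C1} and~\ref{lem:type}, these functions are defined and $C^1$ near $(\bar u_0,T_i)$. At that point $c^i_j=0$ for $j<l_i$, while $c^i_{l_i}\ne0$.

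\begin{Lem}\label{lem:trans}
The differentials $D_{u_0}c^i_j(\bar u_0,T_i)$, for $1\le i\le n$ and $j<l_i$, are linearly independent on $C_c^\infty(0,\infty)$. For each $i$ there is $j<l_i$ with $\partial_tc^i_j(\bar u_0,T_i)\ne0$.
\end{Lem}

\begin{proof}[Proof of Theorem~\ref{th:exist}]
Let $q(t)=(t+1)\prod_i(T_i-t)^{l_i}$. Let $f$ range over a small closed ball about $0$ in the space of polynomials of degree less than $\sum l_i$. Fix a smooth, odd, nondecreasing function $\Theta$ with $\Theta(x)=x$ near $0$ and $\Theta(x)=\pi/2$ for large $x$. Take the initial data
\[
v_0(r)=\Theta\big(\epsilon r^{-\gamma}P_{q+f}(r,0)\big).
\]
Since $q(0)>0$ and $2\deg q>\gamma$, the function $u_0=\pi/2-v_0$ has the required form. By comparison, $|v|\le\pi/2$.

As $\epsilon\to0$ we have $w_{T,T}/\epsilon\to(P_{q+f})_{T,T}$ in $\HH$ for each $T>0$, uniformly in $f$. By \eqref{eq:taylor} and Lemma~\ref{lem:coef},
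\[
\epsilon^{-1}c_j(\psi_{T_i,T_i})\to\beta_jT_i^{j-\gamma/2}(q+f)^{(j)}(T_i)/j!,\qquad j\le l_i,
\]
uniformly in $f$. By Hermite interpolation, the right-hand sides with $j<l_i$ define a linear isomorphism in $f$. The Brouwer degree therefore gives $f=f_\epsilon\to0$ for which $c_j(\psi_{T_i,T_i})=0$ for all $i$ and $j<l_i$. For small $\epsilon$ also $c_{l_i}(\psi_{T_i,T_i})\ne0$, so $T_i$ is singular of order $l_i$.

It remains to exclude other singular times along a sequence $\epsilon\to0$. Lemma~\ref{lem:limit} gives $w/\epsilon\rightsquigarrow q$ on $(0,\infty)$. By \eqref{eq:dom} and local estimates up to $t=0$, the convergence to $P_q$ is locally uniform on $(0,\infty)\times[0,\infty)$. At a singular time $T$ we have $v(0,T)=0$. Since $\phi_l$ changes sign for $l\ge1$, Lemma~\ref{lem:type} shows that $v$ then takes both signs arbitrarily close to $(0,T)$, at times before $T$.

Choose $r_1>0$ and $t_1\in(0,T_1)$ with $P_q>0$ on $[0,r_1]\times[0,t_1]$. For small $\epsilon$, comparison with $0$ gives $v\ge0$ on this rectangle. So $(0,t_1]$ contains no singular time.

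Fix $t_2>T_n$ and let $\sigma$ be the sign of the leading coefficient of $q$. All roots of $q$ are real and less than $t_2$. Hence $\sigma q^{(j)}(t_2)>0$ for $j\le\deg q$, and $\sigma P_q(\cdot,t_2)>0$. Choose $r_2$ with $\sigma P_{q+f}>0$ on $[r_2,\infty)\times[0,t_2]$ for all $f$. For small $\epsilon$, comparison gives $\sigma v\ge0$ there. Lemma~\ref{lem:inner} and the local convergence give $\sigma v(\cdot,t_2)\ge0$ on $(0,r_2]$. Thus $\sigma v\ge0$ for all $t\ge t_2$, and $(t_2,\infty)$ contains no singular time.

On $[t_1,t_2]$, Lemma~\ref{lem:inner} confines the singular times to arbitrarily small neighborhoods of the $T_i$. By Lemma~\ref{lem:small}, along a subsequence those near $T_i$ are the real roots of a polynomial of degree $l_i$. By \eqref{eq:mult}, $T_i$ is a root of multiplicity $l_i$, so there is no other.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:normal}]
Put $v=\bar u(0,T)-u$. Let $(l,\sigma)$ and $b$ be given by Lemmas~\ref{lem:type} and~\ref{lem:near} for $\bar u$, and set $\alpha=(b/h)^{1/\gamma}$. Let $\varepsilon\in(0,1)$ and $I=[T-\rho,T+\rho]$. For $u_0\in X$, let $\mathcal P(u_0)$ be the set of $p\in\mathbb P_l$ whose complex roots lie in the disc $|z-T|<\rho$ and which satisfy
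\[
v(0,t)=\tfrac\pi2\sigma\sgn p(t)\ \text{ on }I,\qquad \sup_{t\in I,\ p(t)\ne0}\big|R(t)\Gamma[bp](t)-1\big|<\varepsilon/2 .
\]
By Lemma~\ref{lem:type} and \eqref{eq:mult}, every such $p$ satisfies (i). For small $\rho$, Lemma~\ref{lem:near} gives $\mathcal P(\bar u_0)=\{(t-T)^l\}$.

\emph{Lower semicontinuity.} Let $p\in\mathcal P(u_0)$ and $u_{0,k}\to u_0$. Write $p=\tilde p\prod_i(t-t^i)^{m_i}$, where the $t^i$ are the real roots. Apply Lemma~\ref{lem:near} to $u$ at each $t^i$. Along a subsequence, it gives $p^i_k\to(t-t^i)^{m_i}$ such that $v_k$ follows $\sigma_ib_ip_k^i$ at $t^i$. The sign of $v(0,t)$ just after $t^i$ shows that $\sigma_i=\sigma\sgn p^{(m_i)}(t^i)$. Put $p_k=\tilde p\prod_ip^i_k$, so that $p_k\to p$. We claim that $p_k\in\mathcal P(u_{0,k})$ for large $k$.

It suffices to check both conditions along an arbitrary convergent sequence $t_k\in I$. If the limit is regular for $u$, they follow from Corollary~\ref{cor:reg}. If the limit is $t^i$, the sign condition holds by the value of $\sigma_i$. With $b_i'=b|p^{(m_i)}(t^i)|/m_i!$ we also have
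\[
R_k(t_k)\Gamma[bp_k](t_k)=(1+o(1))\,\frac{\Gamma[b_i'p^i_k](t_k)}{\Gamma[b_ip^i_k](t_k)} .
\]
The quotient lies between $1$ and $(b_i/b_i')^{1/\gamma}$. If $t^i$ is neutral we choose $b_i=b_i'$. Otherwise $(b_i/b_i')^{1/\gamma}=\lim_{t\to t^i}R\,\Gamma[bp]$, which differs from $1$ by less than $\varepsilon/2$. This proves the claim.

\emph{Continuous selection.} It follows that $\mathcal U=\{u_0:\mathcal P(u_0)\ne\emptyset\}$ is open and that $\mathcal P$ is lower semicontinuous on $\mathcal U$. So is its convex hull. By Michael's theorem \cite[Theorem 3.1$'''$]{M}, a lower semicontinuous map from a metric space to the nonempty convex subsets of $\R^l$ has a continuous selection. Let $u_0\mapsto p$ be a continuous selection of the convex hull.

All members of $\mathcal P(u_0)$ have the same real roots, multiplicities and signs. So $p$ has them too, which gives (i) and the first part of (ii). Let $\Gamma_0$ be defined like $\Gamma$, but using only the real roots. For $d\ge8$ the two coincide. Let $d=7$, $\hat p\in\mathcal P(u_0)$ and $t\in I$. If a root of $\hat p$ nearest to $t$ is not real, then $|\hat p(t)|\le\delta_{\hat p}(t)^2$, and so $\Lambda(\delta_{\hat p}(t))\le C\rho^{1/2}|\log\rho|\,|\hat p(t)|^{-1/2}$. For small $\rho$ we thus have $|R\,\Gamma_0[b\hat p]-1|\le\varepsilon$ in all cases. At each $t$ this bound confines $|\hat p(t)|$ to an interval that depends only on $u_0$. It therefore passes to convex combinations, which proves (ii).

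\emph{The topological argument.} By Lemma~\ref{lem:trans} and the inverse function theorem, there is a continuous family $u_0^x\in\bar u_0+C_c^\infty(0,\infty)$, indexed by small $x=(x^i_j)_{i\le n,\,j<l_i}$, with $u_0^0=\bar u_0$ and $c^i_j(u^x_0,T_i)=x^i_j$. Let $(l_i,\sigma_i)$ now be the mode of $T_i$ for $\bar u$. Define a continuous map $x\mapsto\hat x$ by
\[
p_i(u_0^x)=(t-T_i)^{l_i}+\sigma_i\sum_{j<l_i}\hat x^i_j\,(t-T_i)^j .
\]
Let $x\ne0$. Choose $i$ with $x^i\ne0$, and let $j$ be the first index with $x^i_j\ne0$. By Lemma~\ref{lem:coef}, $T_i$ is regular if $j=0$ and has order $j$ otherwise. In both cases $v^i(0,t)$ has the sign of $x^i_j$ just after $T_i$. By (i) and (ii), $\hat x^i_j$ is nonzero and has the sign of $x^i_j$. So the segment from $x$ to $\hat x$ avoids $0$. The map $x\mapsto\hat x$ therefore has degree one on every small ball about $0$, and the image of that ball is a neighborhood of $0$. This proves (iii).
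\end{proof}

\begin{remark}\label{rem:exact}
Let $d\ge8$ and put $a(t)=R(t)^\gamma\sin v(0,t)$, with $a=0$ at singular times. Consider the pairs $(p,p/a)$ in which $p\in\mathbb P_l$ vanishes at each singular time in $I$ at least to its order. For $u_0\in\mathcal U$ they form a nonempty finite-dimensional affine subspace of $\mathbb P_l\times C(I)$. The construction of $p_k$ above shows that this subspace is lower semicontinuous in $u_0$. Michael's theorem also holds for nonempty closed convex subsets of a Banach space \cite[Theorem 3.2$''$]{M}. Hence, near $\bar u_0$, we can write $a(t)=e(u_0,t)\,p(t)$ with $p$ continuous in $u_0$ and with $e$ continuous and nowhere zero.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{th:generic}]
(i) The set $\Sigma$ is nonempty by Theorem~\ref{th:exist}. Let $\bar u_0\in\Sigma$ have the singular times $T_1,\dots,T_n$ in $(0,T_*)$. For $u_0$ near $\bar u_0$, Corollary~\ref{cor:reg} shows that all singular times in $(0,T_*]$ lie close to the $T_i$. By Theorem~\ref{th:normal}, the orders of those near $T_i$ add up to at most $l_i$. Counting the times and their total order, we see that $u_0\in\Sigma$ exactly when there is one singular time $t_i$ of order $l_i$ near each $T_i$. By Lemma~\ref{lem:coef} this means
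\[
c^i_j(u_0,t_i)=0,\qquad 1\le i\le n,\quad j<l_i .
\]
By the second part of Lemma~\ref{lem:trans}, for each $i$ one of these equations determines $t_i$ as a $C^1$ function of $u_0$. After substitution, $\sum(l_i-1)$ equations for $u_0$ remain. Their differentials are independent by the first part of that lemma.

(ii) Let $\mathcal G(T_*)$ be the set of data whose singular times in $(0,T_*]$ all have order one. Given $\bar u_0$, apply Theorem~\ref{th:normal} at its finitely many singular times in $(0,T_*]$, and Corollary~\ref{cor:reg} at the other times. If all the orders are one, then all $p_i$ are linear. Hence $\mathcal G(T_*)$ is open, and so is the set of data whose first singular time has order one. In general, Theorem~\ref{th:normal}(iii) gives data arbitrarily close to $\bar u_0$ for which each $p_i$ has $l_i$ simple real roots. These data belong to $\mathcal G(T_*)$, and they blow up before $T_*$ if $\bar u$ does. The two density claims follow, the second by Baire's theorem.

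(iii) If $u_0\to j\pi$ at infinity, then $\psi_{T,T}\to(\frac\pi2-j\pi)y^\gamma$ as $T\to\infty$. By Corollary~\ref{cor:reg} all large times are regular, uniformly for nearby data. The argument in (ii) uses only compactly supported perturbations, so it applies.
\end{proof}

We end the section with the estimate for the boundary layer.

\begin{proof}[Proof of Lemma~\ref{lem:inner}]
Assume that $\sigma=1$. The stationary solutions $w_k^*=r^\gamma Q(r/\lambda_k)$ satisfy $w_k^*/\epsilon_k\to q(t_0)$ pointwise and boundedly. For each small $\tau$, \eqref{eq:taylor} gives
\[
\lim_{k\to\infty}\|(w_k-w_k^*)_{t_0,\tau}\|/\epsilon_k=\|(P_q)_{t_0,\tau}-q(t_0)\|\le C\tau .
\]
By Lemma~\ref{lem:point}, for large $k$,
\begin{equation}\label{eq:close}
|w_k-w_k^*|\le C\tau\epsilon_k\qquad\text{for }r^2\le\tau,\ |t-t_0|\le\tau/2 .
\end{equation}
Since $\tau$ is arbitrary, $\xi^\gamma|u_k(\lambda_k\xi,t_k+\lambda_k^2t)-U(\xi)|\to0$ uniformly on bounded sets of $(\xi,t)$. Lemma~\ref{lem:barrier} then places $u_k(\lambda_k\xi,t_k+\lambda_k^2t)$ between $U((1-o(1))\xi)$ and $U((1+o(1))\xi)$ for $\xi\le1$ and $|t|\le1$. So $t_k$ is regular, $u_k(0,t_k)=0$, $R_k(t_k)/\lambda_k\to1$, and $v_k(\cdot,t_k)>0$ on $(0,\lambda_k]$. For $r\ge\lambda_k$ we have $w_k^*\ge c\epsilon_k$. Hence \eqref{eq:close}, with a fixed small $\tau$, gives positivity up to $r_0=\sqrt\tau$.
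\end{proof}

\section{A priori estimates at a singular time}\label{sec:sing}

We show that at a singular time the solution approaches an equatorial map, and that it does so no faster than a power of $\tau$.

\begin{Lem}\label{lem:conv}
For every solution and every $T>0$, the limit $v(0,T)$ exists and $\psi_{T,\tau}\to v(0,T)y^\gamma$ in $\HH$ as $\tau\to0$. It lies in $\frac\pi2+\pi\mathbb Z$ if $T$ is regular and in $\pi\mathbb Z$ if $T$ is singular.
\end{Lem}

\begin{proof}
The regular case is clear, so let $T$ be singular. The function $Z(s)=(\partial_tw)_{T,e^{-s}}$ solves the equation in \eqref{eq:lin} with $V=g'(v)$. By \eqref{eq:interior}, $|\partial_yZ|\le C(s)y^{\gamma-3}$ near $y=0$, which is square integrable because $d\ge7$. So $Z$ is a variational solution, and the energy identity gives
\[
\int_{s_1}^\infty\!\!\int\sin^2v\;y^{-2}Z^2\,d\nu\,ds<\infty,\qquad s_1>-\log T .
\]
Let $v^\tau(r,t)=v(\sqrt\tau r,T+\tau t)$. Then $r^\gamma\partial_tv^\tau=\tau^{1-\gamma/2}(\partial_tw)(\sqrt\tau r,T+\tau t)$. Since $\gamma\le2$, it follows that $\partial_t\cos v^\tau\to0$ in $L^2_{\rm loc}(\{r>0,\ t<0\})$. By \eqref{eq:interior} the family $v^\tau$ is smoothly precompact in this region, so each of its limits is one of the stationary solutions \eqref{eq:stat}. Along the corresponding sequence, $\psi_{T,\tau}=y^\gamma v^\tau(y,-1)$ converges in $\HH$. Corollary~\ref{cor:reg} excludes the limits $u=j\pi+U(ar)$. The set of limit points of $\psi_{T,\tau}$ is connected, so it is a single point $j\pi y^\gamma$. Finally, Lemma~\ref{lem:point} gives $|v(\sqrt\tau,T)-j\pi|\le C\|\psi_{T,\tau}-j\pi y^\gamma\|\to0$.
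\end{proof}

\begin{Lem}\label{lem:finite}
If $u_0\in X$ and $v(0,T)=0$, then $\|\psi_{T,\tau}\|\ge\tau^C$ for some $C$ and all small $\tau$.
\end{Lem}

\begin{proof}
By Lemmas~\ref{lem:conv} and~\ref{lem:point}, after a rescaling we have $|v|\le\eta r^{-\gamma}$ for $r\le1$ and $|t-T|\le2$, with $\eta$ as small as we like. Apply Lemma~\ref{lem:barrier}, with $a=0$ and $\epsilon=1$, to the solutions $\pm v-\pi/2$ of \eqref{eq:u}. It gives $|v|\le\pi/2+U(r)<\pi$ in a neighborhood of $(0,T)$.

We adapt the frequency function of \cite{P}. Write $\psi=\psi_{T,e^{-s}}$ and $v=y^{-\gamma}\psi$. Let $G(v)=\frac{d-1}2(v^2-\sin^2v)$, so that $G'=g$. Put $\Xi=L\psi+y^{\gamma-2}g(v)$ and
\[
H=\|\psi\|^2,\qquad E=\int\big(\psi_y^2+2y^{2\gamma-2}G(v)\big)d\nu,\qquad D=\langle\Xi,\psi\rangle=\int\big(\psi_y^2+y^{2\gamma-2}vg(v)\big)d\nu .
\]
We have $H>0$, since otherwise (BU), applied for every $r_0>0$, would give $v(\cdot,0)\equiv0$. Equation \eqref{eq:psi} gives $H'=\gamma H-2D$ and $E'=\gamma D-2\|\Xi\|^2$; the integrations by parts are justified by \eqref{eq:interior}. Using $D^2\le H\|\Xi\|^2$, we obtain
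\[
\Big(\frac EH\Big)'\le\Big(\gamma-\frac{2D}H\Big)\frac{D-E}H\le\Big(\gamma-\frac{2E}H\Big)\frac{D-E}{H} .
\]
The function $vg(v)-2G(v)=(d-1)\sin v\,(\sin v-v\cos v)$ is nonnegative for $|v|\le\pi$ and is bounded in absolute value by $Cv^2$. For large $s$, the inequality $|v|>\pi$ can hold only where $y^{-2}\le Ce^{-s}$. Hence $D-E\ge-Ce^{-s}H$. So $(E/H)'\le Ce^{-s}E/H$ whenever $E/H\ge\gamma/2$, and $E/H$ is bounded. Since $vg(v)\le CG(v)$, we have $D\le CE$. Therefore $H'\ge-CH$.
\end{proof}

\section{Estimates for spectral coefficients}

For $d=7$ the function $\phi_1$ lies in the kernel of $A$, so the evolution of its coefficient is decided by the nonlinear term. We compute it first.

\begin{Lem}\label{lem:neutral}
Let $d=7$ and put $b(\psi)=|\langle\psi,\phi_1\rangle|/\beta_1$. If $\psi_k\in\mathcal D$, $\psi_k\to0$ and $\psi_k/\|\psi_k\|\to\pm\phi_1$, then
\[
\sqrt{h/b(S^2\psi_k)}-\sqrt{h/b(S\psi_k)}\to\kappa .
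\]
Consequently there is $\zeta\in(0,1)$ such that $b(S^2\psi)\le b(S\psi)$ for all $\psi\in\HH$ with $\|\psi\|\le\zeta$ and $\|\psi-\langle\psi,\phi_1\rangle\phi_1\|\le2\zeta|\langle\psi,\phi_1\rangle|$.
\end{Lem}

\begin{proof}
Assume that the sign is $+$. Put $\epsilon_k=b(\psi_k)$ and $\lambda_k=\sqrt{\epsilon_k/h}$. By Lemma~\ref{lem:limit}, the solutions with $(w_k)_{0,1}=\psi_k$ satisfy $w_k/\epsilon_k\rightsquigarrow t$ on $(-1,1)$. Let $\hat v_k=y^{-2}S_s\psi_k$. For $1\le s\le2$, Lemma~\ref{lem:inner} gives $\hat v_k(\lambda_k\xi,s)\to-Q(\xi)$, and Lemma~\ref{lem:point} gives $|\hat v_k|\le C\epsilon_ky^{-2}e^{y^2/14}$. Hence, with $y=\lambda_k\xi$,
\[
|g(\hat v_k)\phi_1|\,e^{-y^2/4}\le C\min(\xi^{-2},\xi^{-6}).
\]
Here $d\nu=y^2e^{-y^2/4}dy/(2\sqrt\pi)$, $\phi_1(0)=-1/\beta_1$ and $\beta_1^2=2/3$. By \eqref{eq:psi} and dominated convergence,
\[
b(S^2\psi_k)-b(S\psi_k)=-\frac1{\beta_1}\int_1^2\!\!\int g(\hat v_k)\phi_1\,d\nu\,ds=-\lambda_k^3\Big(\frac{3}{4\sqrt\pi}\int_0^\infty g(Q)\xi^2d\xi+o(1)\Big).
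\]
The last bracket is $2h\kappa+o(1)$. Both $b(S\psi_k)$ and $b(S^2\psi_k)$ equal $(1+o(1))h\lambda_k^2$, so the first claim follows. Since $\kappa>0$, the second claim follows on $\mathcal D$ by contradiction. After decreasing $\zeta$, it extends to $\HH$ by density.
\end{proof}

For $d\ge8$ we set $\zeta=1/2$. We write $\Pi_{<l}$, $\Pi_{\ge l}$ and $\Pi_{>l}$ for the spectral projections of $L$, and we put $\mu_l=e^{\gamma/2-l+1/2}$.

\begin{proof}[Proof of Lemma~\ref{lem:coef}]
\emph{Step 1: invariant manifolds.} Multiply $S-e^{-A}$ by a smooth cut-off in $\|\psi\|^2$. By Lemma~\ref{lem:C1} this gives a $C^{1,\theta}$ map $\tilde S=e^{-A}+\mathcal N$ that agrees with $S$ on a small open ball $B_0$ about $0$. Here $\mathcal N(0)=0$, $D\mathcal N(0)=0$ and $\|D\mathcal N\|\le\eta$, with $\eta$ as small as we like. For $1\le l\le\ell+1$ let
\[
\mathcal W_l=\{\psi\in\HH:\|\tilde S^n\psi\|=O(\mu_l^n)\},\qquad\text{and let }\mathcal W_0=\HH .
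\]
These sets are nested and forward invariant. We recall the Lyapunov--Perron argument (cf.\ \cite{HPS}). The orbits in $\mathcal W_l$ are the solutions, with $\sup_n\mu_l^{-n}\|\psi_n\|<\infty$, of
\[
\psi_n=e^{-nA}f+\sum_{i<n}e^{-(n-1-i)A}\Pi_{\ge l}\mathcal N(\psi_i)-\sum_{i\ge n}e^{-(n-1-i)A}\Pi_{<l}\mathcal N(\psi_i),\qquad f\in\Pi_{\ge l}\HH .
\]
For small $\eta$, this equation and its linearization are contractions in the norm $\sup_n\mu^{-n}\|\psi_n\|$, for all $\mu$ with $|\log(\mu/\mu_l)|\le1/4$. Decrease $\theta$ so that $\mu_l^{1+\theta}$ lies in this range. If $f$ changes by $\hat f$, the change of the orbit solves the linearized equation up to a source of size $O(\mu_l^{(1+\theta)n}\|\hat f\|^{1+\theta})$. So the linearized equation gives the derivative in $f$, and the same estimate shows that this derivative is H\"older continuous. Thus $\mathcal W_l$ is the graph of a $C^1$ map $\Psi_l:\Pi_{\ge l}\HH\to\Pi_{<l}\HH$ with $\Psi_l(0)=0$, $D\Psi_l(0)=0$ and $\|D\Psi_l\|\le C\eta$. Its tangent spaces are
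\begin{equation}\label{eq:tangent}
T_\psi\mathcal W_l=\{f\in\HH:\|D\tilde S^n(\psi)f\|=O(\mu_l^n)\}.
\end{equation}

\emph{Step 2: small orbits in $\mathcal W_1$ stay small.} We claim that $\psi_n=\tilde S^n\psi$ satisfies $\|\psi_n\|\le C\|\psi\|$ for small $\psi\in\mathcal W_1$. For $d\ge8$ this holds because $\|\Pi_{\ge1}\psi_{n+1}\|\le(e^{\gamma/2-1}+2\eta)\|\Pi_{\ge1}\psi_n\|$. For $d=7$, put $x_n=|\langle\psi_n,\phi_1\rangle|$ and $x_n^+=\|\Pi_{>1}\psi_n\|$. Then
\[
|x_{n+1}-x_n|\le2\eta(x_n+x_n^+),\qquad x^+_{n+1}\le x_n^+/e+2\eta(x_n+x_n^+).
\]
Take $\eta\ll\zeta$. As long as $x_n^+>\zeta x_n$, the sequence $x_n^+$ decreases, so $\|\psi_n\|\le C\|\psi\|/\zeta$. Once $x_n^+\le\zeta x_n$, this inequality persists. By Lemma~\ref{lem:neutral}, $x_n$ is then nonincreasing from the next step on, as long as the orbit is small. The claim follows by induction.

In particular, if $B$ is small and $\psi_{T,\tau}\in B\cap\mathcal W_1$, the orbit stays in $B_0$ and is an orbit of $S$. Lemma~\ref{lem:conv} then gives $v(0,T)=0$ and $\psi_n\to0$.

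\emph{Step 3: the coefficients.} For $0\le l\le\ell$ define
\[
c_l(\psi)=\langle\psi-\Psi_{l+1}(\Pi_{>l}\psi),\phi_l\rangle .
\]
These functions are $C^1$ with the stated differentials at $0$, so their differentials are independent on a small ball $B$. Let $\psi\in\mathcal W_l$, and let $\psi'\in\mathcal W_{l+1}$ have the same projection $\Pi_{>l}$. Put $z_n=\tilde S^n\psi-\tilde S^n\psi'$ and $a_n=\langle z_n,\phi_l\rangle$. Then $a_0=c_l(\psi)$, $\Pi_{>l}z_0=0$, and
\[
\|\Pi_{<l}z_n\|\le C\eta\|\Pi_{\ge l}z_n\|,\qquad\|z_{n+1}-e^{-A}z_n\|\le\eta\|z_n\| .
\]
If $c_l(\psi)=0$, then $z_0=0$. By induction on $l$, this shows that $\mathcal W_{l+1}=\{c_0=\dots=c_l=0\}$.

Suppose that $c_l(\psi)\ne0$. As long as the ratio $\vartheta_n=\|\Pi_{>l}z_n\|/|a_n|$ is at most $1$, we have $\vartheta_{n+1}\le\vartheta_n/2+C\eta$. Since $\vartheta_0=0$, for all $n$ we get
\begin{equation}\label{eq:cone}
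z_n=a_n(\phi_l+O(\eta)),\qquad a_{n+1}=e^{\gamma/2-l}(1+O(\eta))\,a_n .
\end{equation}
In particular, $a_n$ keeps the sign of $c_l(\psi)$.

\emph{Step 4: proof of (a).} Let $\psi=\psi_{T,\tau}\in B$. The case $c_0(\psi)=0$ is covered by Step 2. For the other case, we note that there is $\epsilon_1>0$ such that, for any solution and any $\tau'$, the conditions
\[
0<\|\psi_{T,\tau'}\|\le\epsilon_1,\qquad|\langle\psi_{T,\tau'},\phi_0\rangle|\ge\tfrac12\|\psi_{T,\tau'}\|
\]
imply $v(0,T)=\frac\pi2\sgn\langle\psi_{T,\tau'},\phi_0\rangle$. Otherwise, rescale a sequence of counterexamples to $T=0$ and $\tau'=1$, and normalize by their norms. Lemma~\ref{lem:limit} gives, along a subsequence, a limit $q$ with $|q(0)|\ge1/2$, and this contradicts Lemma~\ref{lem:inner}. We take $\epsilon_1$ smaller than the radius of $B_0$.

If $c_0(\psi)\ne0$, use \eqref{eq:cone} with $l=0$, and let $n$ be the first index with $|a_n|\ge\epsilon_1/10$. If $B$ is small, Step 2 shows that the orbit of $\psi'$ stays much smaller than $\epsilon_1$. So the orbit of $\psi$ stays in $B_0$ up to time $n$, and $S^n\psi$ satisfies the two conditions. This proves (a).

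\emph{Step 5: proof of (b).} Suppose that $c_0=\dots=c_{l-1}=0\ne c_l$ at $\psi$, with $l\ge1$. Both orbits in Step 3 tend to $0$. Since $D\mathcal N(0)=0$ and $D\Psi_l(0)=0$, we may replace $\eta$ there by a sequence tending to zero. So $z_n=a_n(\phi_l+o(1))$. Also $\|\tilde S^n\psi'\|=O(\mu_{l+1}^n)=o(|a_n|)$. Hence $S^n\psi/\|S^n\psi\|\to\sgn(c_l)\phi_l$. Lemma~\ref{lem:C1}, used for $1\le s\le2$, extends this convergence to all scales, so $T$ has mode $(l,\sgn c_l)$.

If instead $c_0=\dots=c_\ell=0$, then $\|S^n\psi\|=O(\mu_{\ell+1}^n)$. This excludes a mode with $l\le\ell$, for which $\|S^{n+1}\psi\|/\|S^n\psi\|\to e^{\gamma/2-l}>\mu_{\ell+1}$. These cases and the regular case $c_0\ne0$ are exhaustive, so (b) follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:type}]
By Lemma~\ref{lem:conv} only the existence of the mode remains to be shown. Choose $\ell$ so large that the decay $O(\mu_{\ell+1}^n)$ contradicts Lemma~\ref{lem:finite}. For small $\tau$ we have $\psi_{T,\tau}\in B$. At this point $c_0=0$, while $c_1,\dots,c_\ell$ do not all vanish. Step 5 above gives the mode.
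\end{proof}

\section{A priori estimates across scales}

Near a zero of $q$ of multiplicity $m$, we choose the center so that $\phi_m$ dominates down to the smallest possible scale. At that scale the zero must split, and we argue by induction. Below we pass to subsequences without changing notation.

\begin{proof}[Proof of Lemma~\ref{lem:small}]
The case $m=0$ is Lemma~\ref{lem:inner}. Let $m\ge1$ and assume the lemma for smaller multiplicities. We may take $t_0=0$ and $c=1$.

\emph{Step 1: the center.} Consider the closed cone
\[
\mathcal C=\{f\in\HH:\|f-\langle f,\phi_m\rangle\phi_m\|\le\zeta\langle f,\phi_m\rangle\}.
\]
By \eqref{eq:taylor} we can fix $\tau_0$ so small that $(P_q)_{0,\tau}$ is interior to $\mathcal C$ for all $\tau\le\tau_0$. We also require that $[-2\tau_0,2\tau_0]$ lie in the interval of convergence and contain no zero of $q$ other than $0$. Put $\tau_j=e^{-j}\tau_0$ and $\tau_\infty=0$. Let $n_k\le\infty$ be maximal such that, for some $T_k\in[-\tau_0,\tau_0]$,
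\[
(w_k)_{T_k,\tau_j}\in\mathcal C\qquad\text{for all integers }0\le j\le n_k .
\]
An infinite supremum is attained, by compactness. The choice of center $0$ shows that $n_k\to\infty$. If $T_*$ is a limit point of $T_k$, then $(P_q)_{T_*,\tau_j}\in\mathcal C$ for all $j$. Letting $j\to\infty$ gives $q(T_*)\phi_0\in\mathcal C$, so $q(T_*)=0$. Thus $T_k\to0$.

\emph{Step 2: the amplitude.} Put $b_{k,j}=\langle(w_k)_{T_k,\tau_j},\phi_m\rangle/(\beta_m\tau_j^m)$. Then $b_{k,0}=(1+o(1))\epsilon_k$. For $j\le n_k$, the norm of $\psi_{T_k,\tau_j}$ is comparable to $b_{k,j}\tau_j^{m-\gamma/2}$. Lemma~\ref{lem:C1} therefore gives
\begin{equation}\label{eq:rec}
b_{k,j+1}=b_{k,j}\Big(1+O\big((b_{k,j}\tau_j^{m-\gamma/2})^\theta\big)\Big).
\end{equation}
If $m>\gamma/2$, the errors are summable, and $b_{k,j}=(1+o(1))\epsilon_k$ uniformly in $j\le n_k$. If $(d,m)=(7,1)$, Lemma~\ref{lem:neutral} shows inductively that $b_{k,j}$ is nonincreasing for $1\le j\le n_k$. In both cases $0<b_{k,j}\le2\epsilon_k$ and $b_{k,j+1}/b_{k,j}\to1$, uniformly in $j\le n_k$.

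\emph{Step 3: rescaled limits.} Let $j_k\to\infty$ be integers with $j_k\le n_k$. With $\tau=\tau_{j_k}$, put
\begin{equation}\label{eq:resc}
\tilde v_k(r,t)=v_k(\sqrt\tau\,r,T_k+\tau t),\qquad\tilde\epsilon_k=b_{k,j_k}\tau^{m-\gamma/2}\to0 .
\end{equation}
By Step 2, $\limsup_k\|(\tilde w_k)_{0,e^i}\|/\tilde\epsilon_k\le2\beta_me^{mi}$ for every integer $i\ge0$. If $n_k-j_k\to\infty$, the same holds for negative $i$. By Lemma~\ref{lem:limit} and \eqref{eq:taylor}, along a subsequence
\begin{equation}\label{eq:poly}
\tilde w_k/\tilde\epsilon_k\rightsquigarrow\tilde q\ \text{ on }\R,\qquad\tilde q\in\mathbb P_m,\qquad\text{and }\ \tilde q=t^m\ \text{ if }n_k-j_k\to\infty .
\end{equation}
Now let $t_k\to0$ with $t_k\ne T_k$ and $\tau_{n_k}=o(|t_k-T_k|)$. Choose $j_k$ so that $\tau_{j_k}$ is comparable to $|t_k-T_k|$. Lemma~\ref{lem:inner}, applied to $\tilde v_k$, gives
\begin{equation}\label{eq:neck}
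v_k(0,t_k)=\tfrac\pi2\sgn(t_k-T_k)^m,\qquad hR_k(t_k)^\gamma=(1+o(1))\,b_{k,j_k}|t_k-T_k|^m .
\end{equation}

\emph{Step 4: the case $n_k=\infty$.} Take $p_k=(t-T_k)^m$. Since $\psi_{T_k,\tau_j}$ stays small for all $j$, Lemma~\ref{lem:conv} gives $v_k(0,T_k)=0$. All other times are covered by \eqref{eq:neck}. If $m>\gamma/2$, this proves the claim, because the logarithmic term in $\Gamma[\epsilon_kp_k]$ is absent or negligible.

If $(d,m)=(7,1)$, then \eqref{eq:poly} shows that the direction of $\psi_{T_k,\tau_j}$ tends to $\phi_1$ as $k,j\to\infty$. By Lemma~\ref{lem:neutral}, the increments of $\sqrt{h/b_{k,j}}$ in $j$ tend to $\kappa$ as $k,j\to\infty$. For bounded $j$ we have $b_{k,j}=(1+o(1))\epsilon_k$. Summing, we get
\[
\sqrt{h/b_{k,j_k}}=(1+o(1))\big(\sqrt{h/\epsilon_k}+\kappa j_k\big),\qquad j_k=\big|\log|t_k-T_k|\big|+O(1).
\]
With \eqref{eq:neck}, this gives $R_k(t_k)\Gamma[\epsilon_kp_k](t_k)\to1$.

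\emph{Step 5: the case $n_k<\infty$.} Let $\tau=\tau_{n_k}$, and let $\tilde v_k$ and $\tilde q$ correspond to $j_k=n_k$. We claim that $\tilde q$ is not of the form $(t-t_*)^m$. Otherwise put $T_k'=T_k+\tau t_*$, so that $T_k'\to0$. By the maximality of $n_k$, there are $i_k\le n_k+1$ with $(w_k)_{T_k',\tau_{i_k}}\notin\mathcal C$. Along a subsequence, one of three cases occurs.
\begin{itemize}
\item If $i_k=i$ is constant, these elements divided by $\epsilon_k$ converge to $(P_q)_{0,\tau_i}$.
\item If $i_k\to\infty$ and $n_k-i_k\to\infty$, then $(T_k'-T_k)/\tau_{i_k}\to0$. By \eqref{eq:poly}, positive multiples of these elements converge to $\phi_m$.
\item If $n_k-i_k$ is constant, positive multiples again converge to $\phi_m$, because $\tilde q=(t-t_*)^m$.
\end{itemize}
Each limit is interior to $\mathcal C$, which is a contradiction.

So $m\ge2$, and every real root $t^i$ of $\tilde q$ has multiplicity $m_i<m$. Apply the induction hypothesis to $\tilde v_k$ at each $t^i$, and replace the factor $(t-t^i)^{m_i}$ of $\tilde q$ by the polynomial so obtained. This gives $\tilde q_k\in\mathbb P_m$ with $\tilde q_k\to\tilde q$, and $\tilde v_k$ follows $\tilde\epsilon_k\tilde q_k$ at each $t^i$. By Lemma~\ref{lem:inner} it does so at all other real points as well. Put
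\[
p_k(t)=\tau^m\tilde q_k\big((t-T_k)/\tau\big).
\]
Let $t_k\to0$ and $\delta=\delta_{p_k}(t_k)$. If $|t_k-T_k|/\tau\to\infty$, then $p_k(t_k)=(1+o(1))(t_k-T_k)^m$ and $\delta=(1+o(1))|t_k-T_k|$, and we conclude by \eqref{eq:neck}. If $|t_k-T_k|\le C\tau$, undoing the scaling gives the sign condition and
\begin{equation}\label{eq:undo}
\frac{1+o(1)}{R_k(t_k)}=\Big(\frac h{b_{k,n_k}|p_k(t_k)|}\Big)^{1/\gamma}+\kappa\,\delta^{-1/2}\log_+\frac\tau\delta .
\end{equation}
Here $b_{k,n_k}=(1+o(1))\epsilon_k$. For $d=7$, the last term differs from $\kappa\Lambda(\delta)$ by at most $\kappa\delta^{-1/2}|\log\tau|$. This is negligible compared with the first term, because $|p_k(t_k)|\le C\delta\tau^{m-1}\le C\delta\tau$. Hence $v_k$ follows $\epsilon_kp_k$ at $0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:near}]
Assume that $\sigma=1$. Fix a small $\tau_0$, and put $\tau_j=e^{-j}\tau_0$ and $b_j=\langle w_{T,\tau_j},\phi_l\rangle/(\beta_l\tau_j^l)>0$. The recursion \eqref{eq:rec} holds for $b_j$, with $m=l$. If $l>\gamma/2$, then $\|\psi_{T,\tau_j}\|$ decays geometrically, so $b_j$ has a limit $b>0$. In the neutral case Lemma~\ref{lem:neutral} gives $\sqrt{h/b_j}=(\kappa+o(1))j$, and we let $b>0$ be arbitrary.

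By Lemma~\ref{lem:limit}, the rescalings \eqref{eq:resc} of $v$ about $T$ at the scales $\tau_j$ satisfy
\begin{equation}\label{eq:self}
\tilde w_j\big/\big(b_j\tau_j^{l-\gamma/2}\big)\rightsquigarrow t^l\quad\text{on }(-1,1).
\end{equation}
As $t\to T$ with $t\ne T$, choose $\tau_j\ge2|t-T|$ comparable to $|t-T|$. Lemma~\ref{lem:inner} gives
\begin{equation}\label{eq:rate}
v(0,t)=\tfrac\pi2\sgn(t-T)^l,\qquad hR(t)^\gamma=(1+o(1))\,b_j|t-T|^l .
\end{equation}
This is the first claim.

Let $u_{0,k}\to u_0$. By \eqref{eq:dom} we can choose $n_k\to\infty$ so slowly that
\[
\max_{j\le n_k}\|(w_k-w)_{T,\tau_j}\|\big/\|w_{T,\tau_j}\|\to0 .
\]
Then \eqref{eq:self} holds for the rescalings of $v_k$ along any $j_k\to\infty$ with $j_k\le n_k$. At the scale $\tau=\tau_{n_k}$, Lemma~\ref{lem:small} gives polynomials $\tilde p_k\to t^l$. Put $p_k(t)=\tau^l\tilde p_k((t-T)/\tau)$. Its roots lie within $o(\tau)$ of $T$.

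Let $t_k\to T$. If $|t_k-T|\ge c\tau$ for some $c>0$, then \eqref{eq:rate} holds for $v_k$ at $t_k$. Also $p_k(t_k)=(1+o(1))(t_k-T)^l$ and $\delta_{p_k}(t_k)=(1+o(1))|t_k-T|$, so the claim follows. If $|t_k-T|=o(\tau)$, we obtain the sign condition and \eqref{eq:undo}, with $b_{n_k}$ in place of $b_{k,n_k}$. For $l>\gamma/2$ we conclude as after \eqref{eq:undo}. In the neutral case $|p_k(t_k)|=\delta$ and $\sqrt{h/b_{n_k}}=(\kappa+o(1))|\log\tau|$. The right-hand side of \eqref{eq:undo} is then $(1+o(1))\kappa\Lambda(\delta)$, which equals $(1+o(1))\Gamma[bp_k](t_k)$.
\end{proof}

\section{Estimates for the linearized flow}\label{sec:lin}

It remains to show that the coefficients at different singular times can be varied independently.

\begin{proof}[Proof of Lemma~\ref{lem:trans}]
We take $\tau$ smaller than $T_1$ and than the gaps $T_{i+1}-T_i$. We also take it so small that the elements $\psi_{T_i,\tau'}$ formed from $\bar v^i$ lie in $B$ for all $\tau'\le\tau$. Put $\tau_j=e^{-j}\tau$ and $L^2=L^2(r^{N-1}dr)$. The linearization of \eqref{eq:w} along $\bar u$ is
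\[
\partial_tZ=\Delta_NZ-g'(\bar v)\,r^{-2}Z .
\]
It is unchanged by shifts of $\bar v$ in $\pi\mathbb Z$. By Hardy's inequality its variational solutions define contractions $K(t,t')$ of $L^2$ for all $t\ge t'\ge0$, across the singular times.

Each $K(t,t')$ has dense range. Indeed, an element orthogonal to the range is the value at time $t$ of an adjoint solution $Z^*$ with $Z^*(t')=0$. After time is reversed, $z=r^{-\gamma}Z^*$ satisfies $|\partial_tz-\Delta_dz|\le(d-1)r^{-2}|z|$. It is bounded in $L^2(\R^d)$, hence pointwise for $r\ge r_0>0$ away from its initial time. By (BU) it vanishes identically.

Fix $T=T_i$ and $l=l_i$, and let $w$ and $\psi$ refer to $\bar v^i$. By \eqref{eq:tangent}, for every $j\ge0$ the $l$ conditions
\begin{equation}\label{eq:cond}
Dc_m(\psi_{T,\tau_j})\,Z_{T,\tau_j}=0,\qquad m<l,
\end{equation}
on a linearized solution $Z$ are equivalent to $\|Z_{T,\tau_k}\|=O(\tau_k^{l-1/2})$ as $k\to\infty$. In particular, they do not depend on $j$. Regarded as conditions on $Z(\cdot,T-\tau_j)$, they define a closed subspace $E_j\subset L^2$. It has codimension $l$, because the $Dc_m$ are independent and $L^2$ is dense in $\HH$.

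Let $Y\subset C_c^\infty(0,\infty)$ be a subspace such that $K(T-\tau_j,0)Y$ is dense in $L^2$ for all $j$. Let $Y'\subset Y$ consist of the data whose solutions satisfy \eqref{eq:cond}. Then $Y'$ has codimension $l$ in $Y$. Moreover, $K(T-\tau_j,0)Y'$ is dense in $E_j$, since a dense subspace meets a closed subspace of finite codimension densely. We claim that $K(T,0)Y'$ is dense in all of $L^2$.

Fix $\chi_0,\dots,\chi_{l-1}\in C_c^\infty(0,\infty)$ biorthogonal in $\HH$ to $\phi_0,\dots,\phi_{l-1}$. Let $\varphi\in C_c^\infty(0,\infty)$. As $j\to\infty$, we have $\varphi(\sqrt{\tau_j}\,\cdot)\to0$ in $\HH$ and $Dc_m(\psi_{T,\tau_j})\to\langle\cdot,\phi_m\rangle$. So there are numbers $a_{j,m}\to0$ with
\[
\varphi_j:=\varphi+\sum_{m<l}a_{j,m}\,\chi_m(\cdot/\sqrt{\tau_j})\in E_j .
\]
Then $\varphi_j\to\varphi$ in $L^2$. The time-independent function $\varphi$ solves the linearized equation up to an error bounded in $L^2$, so $K(T,T-\tau_j)\varphi\to\varphi$. Hence $K(T,T-\tau_j)\varphi_j\to\varphi$. Each of these elements lies in the closure of $K(T,0)Y'$, which proves the claim. By the dense range property, $K(t,0)Y'$ is dense for all $t\ge T$.

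Start with $Y=C_c^\infty(0,\infty)$ and apply this successively at $T_1,\dots,T_n$. The conditions \eqref{eq:cond} at all these times cut out a subspace of codimension $\sum l_i$. A variation $z_0$ of $u_0$ corresponds to $Z(\cdot,0)=-r^\gamma z_0$, so this is the first assertion.

For the second assertion, suppose that $\partial_tc^i_m(\bar u_0,T)=0$ for all $m<l$. Then $\partial_T\psi_{T,\tau}$ is tangent to $\mathcal W_l$. Differentiating $S^j\psi_{T,\tau}=\psi_{T,\tau_j}$ in $T$ and using \eqref{eq:tangent}, we get $\|(\partial_tw)_{T,\tau_j}\|=O(\tau_j^{l-1/2})$. On the other hand, the convergence in \eqref{eq:self} is smooth for $r>0$, and $\partial_tP_{t^l}=lP_{t^{l-1}}$ does not vanish identically at $t=-1/e$. By Fatou's lemma, $\|(\partial_tw)_{T,\tau_{j+1}}\|\ge cb_j\tau_j^{l-1}$ for large $j$. Since $b_j\ge cj^{-2}$, this is a contradiction.
\end{proof}

\end{document}
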